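\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\opt}{\mathit{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\CC}{\textsc{Chordal Completion}}
\newcommand{\OC}{\textsc{Operation Count}}
\newcommand{\MF}{\textsc{Minimum Fill-in}}
\newcommand{\defproblem}[3]{\begin{center}\fbox{\begin{minipage}{0.95\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Goal:} #3\end{minipage}}\end{center}}

\title{Approximating Sparse Elimination Orderings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

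\begin{abstract}
We study polynomial-time approximation of elimination orderings for sparse Gaussian elimination. Our main result is an $\OO(\log^{3/2} t)$-approximation for finding a chordal supergraph with the fewest edges, or equivalently the sparsest Cholesky factor, where $t$ is the treewidth of the input. The same ordering is within $\OO(\log^2 t)$ of the least operation count. To our knowledge these are the first polylogarithmic ratios for general graphs: the ratios of Agrawal, Klein and Ravi (1993) are polynomial in the maximum degree.

The algorithm resembles the terminal technique of Anand, Lee, Li and Saranurak (STOC'24) for small sparse cuts. For each $k$ we shrink a set of terminals by LP rounding, keeping all other vertices eliminable with degree $\OO(k\sqrt{\log k})$. We then merge the solutions for all $k$ at a constant loss.

We also obtain results for \MF{}, where only the added edges are counted: an $\OO(\log^{3/2}\opt)$-approximation on graphs of bounded degeneracy, and a constant-factor approximation on planar and minor-free graphs.
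\end{abstract}

\tableofcontents

\section{Introduction}

Given a graph $G$, \emph{eliminating} a vertex means turning its neighborhood into a clique and then deleting it. If the vertices are eliminated in the order $\sigma$, the \emph{elimination degree} $d_\sigma(v)$ is the number of neighbors that $v$ has when its turn comes. This process models Gaussian elimination on a sparse symmetric positive definite matrix whose nonzero pattern is $G$~\cite{Ros72}. The Cholesky factor has $\sum_v d_\sigma(v)$ nonzeros below the diagonal, and computing it takes $\Theta(n+\sum_v d_\sigma(v)^2)$ arithmetic operations. Choosing $\sigma$ is therefore the first step of a sparse direct solver, and heuristics such as nested dissection~\cite{Geo73,LRT79} have been in use for fifty years. In graph terms, the least value of $\sum_v d_\sigma(v)$ is the least number of edges in a chordal supergraph of $G$, and computing it is NP-hard~\cite{Yan81}.

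The best general guarantee we know of is due to Agrawal, Klein and Ravi~\cite{AKR93}, who combined nested dissection with the separator algorithm of Leighton and Rao~\cite{LR99}. On a graph with $n$ vertices, $m$ edges and maximum degree $\Delta$, their ordering has ratio $\OO(\min\{\sqrt{\Delta}\log^4 n,\ m^{1/4}\log^{3.5}n\})$ for the number of nonzeros and $\OO(\Delta\log^6 n)$ for the operation count. Better separator algorithms reduce the exponents of the logarithms, but the polynomial factors remain.

This sets these two objectives apart from their relatives. The least value of $\max_v d_\sigma(v)$ is the treewidth, which has an $\OO(\sqrt{\log \opt})$-approximation~\cite{FHL08}. Pathwidth, treedepth and the smallest interval supergraph all have ratios that are at most logarithmic~\cite{Ana26,CHKR10}, whatever the degrees. So we ask: is there a polylogarithmic approximation for the sparsest elimination ordering of an arbitrary graph?

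In this work we show that there is. The ratio is in fact polylogarithmic in the treewidth, and so it can be much smaller than any growing function of $n$.

\subsection{Our results}

All our algorithms are randomized, run in polynomial time, and meet their guarantees with high probability. We write $t=\max\{2,\tw(G)\}$.

\paragraph{General graphs.} We first state the two problems.

\defproblem{\CC}{Graph $G$}{Find a chordal supergraph of $G$ with the fewest edges in total. Equivalently, find an ordering $\sigma$ minimizing $\sum_v d_\sigma(v)$.}
\defproblem{\OC}{Graph $G$}{Find an ordering $\sigma$ minimizing $\sum_v d_\sigma(v)^2$.}

Our main theorem treats every $\ell_p$ norm of the vector $d_\sigma$ at once.

\begin{theorem}\label{thm:main}
Given a graph $G$, one can compute an ordering $\pi$ such that for every $p\in[1,\infty]$ and every ordering $\sigma$,
\[
\|d_\pi\|_p\le \OO\big(\log^{1/2+1/p}t\big)\cdot\|d_\sigma\|_p ,
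\]
with an absolute hidden constant. In particular, $\pi$ is an $\OO(\log^{3/2}t)$-approximation for \CC{} and an $\OO(\log^2 t)$-approximation for \OC.
\end{theorem}

For $p=\infty$ this equals the ratio of~\cite{FHL08} for treewidth, which we use as a subroutine.

\paragraph{Minor-free graphs.} On planar graphs, nested dissection produces $\OO(n\log n)$ nonzeros~\cite{LRT79}, and so it is an $\OO(\log n)$-approximation for \CC. We remove the logarithm.

\begin{theorem}\label{thm:minor}
Fix a graph $J$. If $G$ excludes $J$ as a minor, the ratio in Theorem~\ref{thm:main} can be replaced by a constant that depends only on $J$.
\end{theorem}

\paragraph{Applications.} In \MF{} we again look for a chordal supergraph, but we pay only for the added edges. This is harder to approximate when $G$ is close to chordal. Natanzon, Shamir and Sharan~\cite{NSS00} gave the ratio $8\,\opt$ in general and $\OO(\Delta^{2.5}\log^4(\Delta\,\opt))$ for maximum degree $\Delta$. Fomin, Philip and Villanger~\cite{FPV15} gave $\OO(\log \opt)$ on planar graphs and $\OO(\sqrt{\opt}\log\opt)$ on minor-free graphs. We improve all three bounds for restricted graphs.

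\begin{theorem}\label{thm:fill}
On graphs of degeneracy $\delta\ge1$, \MF{} has an approximation algorithm with ratio $\OO(\delta^2\log(2\delta)+\log^{3/2}(\opt+1))$. On graphs that exclude a fixed minor, it has a constant-factor approximation algorithm.
\end{theorem}

We do not obtain a polylogarithmic ratio for \MF{} on dense graphs. Table~\ref{tab:results} compares the old and new bounds.

\begin{table}[htbp]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Problem}&\textbf{Graphs}&\textbf{Earlier ratio}&\textbf{New ratio}\\\hline
\CC&all&$\tilde\OO(\min\{\sqrt\Delta,m^{1/4}\})$&$\OO(\log^{3/2}t)$\\\hline
\OC&all&$\tilde\OO(\Delta)$&$\OO(\log^2t)$\\\hline
\CC&planar&$\OO(\log n)$&$\OO(1)$\\\hline
\MF&bounded degeneracy&polynomial in $\opt$&$\OO(\log^{3/2}\opt)$\\\hline
\MF&minor-free&$\OO(\sqrt{\opt}\log\opt)$&$\OO(1)$\\\hline
\MF&planar&$\OO(\log\opt)$&$\OO(1)$\\\hline
\end{tabular}
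\caption{Our results. The notation $\tilde\OO$ hides powers of $\log n$.}\label{tab:results}
\end{table}

\subsection{Technical highlight}

Our first technique has a parallel in the work of Anand, Lee, Li and Saranurak~\cite{ALLS24} on sparse cuts with $k$ edges. They replace the vertex set by a \emph{sample set} of terminals, thin enough that the set they seek holds only $\Theta(k\log k)$ terminals. Their LP rounding loses only the logarithm of this number. It therefore returns a set whose boundary is a small constant fraction of its number of terminals, whatever the value of $n$.

Like them, we seek a loss that depends only on $k$, and we round an LP on terminals, with the same choice of parameters, to find the parts of a graph that can be eliminated with degree about $k$. Their sample sets preserve the sizes of sets, whereas our terminals must preserve the ability to eliminate a set cheaply. We build such terminals by iteration, and the boundary found in one round becomes the terminal set of the next.

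Our second technique is a lemma on postponing vertices. In any ordering, an arbitrary set $M$ can be moved to the end, together with at most $2|M|$ other vertices, while the maximum elimination degree grows by a factor of at most $4$. This lets us solve each degree scale separately and merge the answers.

\subsection{Related work and connections to FPT algorithms}

\paragraph{Nested dissection and hardness.} Gilbert~\cite{Gil88} showed that some nested dissection ordering is within $\OO(\Delta\log n)$ of the fewest nonzeros. \MF{} has no approximation scheme unless $\mathrm{P}=\mathrm{NP}$~\cite{CS20}, and no constant-factor approximation under the Small Set Expansion Hypothesis~\cite{WAPL14}. Bonnet~\cite{Bon26} recently proved that approximating treewidth within any constant is NP-hard. Hence the ratio in Theorem~\ref{thm:main} cannot be made constant unless NP has efficient randomized algorithms.

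\paragraph{Deletion to small treewidth.} The closest algorithmic work is that of Gupta, Lee, Li, Manurangsi and W{\l}odarczyk~\cite{GLLMW19}. They find a small set whose deletion leaves treewidth $k$ by repeatedly separating the current solution into small groups, using the LP rounding of~\cite{Lee19,CKR04}. Our iteration follows theirs. Bansal, Reichman and Umboh~\cite{BRU17} give a bicriteria algorithm for the same problem. In these works the deleted vertices disappear. For us they are eliminated later, so they count towards the degrees of their neighbors, and each remaining component must also have a small boundary. We enforce this with extra LP constraints and an uncrossing step. Similar uncrossing arguments appear in min-max partitioning~\cite{BFK14} and in the theory of lean tree decompositions~\cite{BD02}.

\paragraph{Connection to FPT algorithms.} \MF{} has a polynomial kernel~\cite{KST99} and a subexponential parameterized algorithm~\cite{FV13}. The approximations of~\cite{NSS00,FPV15} are based on kernels, while ours is not. Sets with small boundary and small treewidth are called protrusions in kernelization, and we borrow the closure under lowest common ancestors from that literature~\cite{FLMS12}.

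\section{Overview}

Let $h_k(\sigma)$ be the number of vertices with $d_\sigma(v)>k$. Up to constant factors, $\sum_v d_\sigma(v)$ equals $n+\sum_k k\,h_k(\sigma)$, where $k$ ranges over powers of $4$. We approximate each term separately and then combine the results.

\subsection{Approximating one scale}

Fix $k$ and let $K=\Theta(k\sqrt{\log k})$. We keep a terminal set $T$ such that $V\setminus T$ can be eliminated first, with all degrees at most $K$. We start with $T=V$, and we want to reach $|T|=\OO(\log k)\,h_k(\sigma)$ for the unknown optimal ordering $\sigma$.

Cut the elimination forest of $\sigma$ into parts with fewer than $s=\Theta(k\log k)$ terminals each. This shows that some set of $\OO(h_k(\sigma)+k|T|/s)$ vertices separates $G$ into components with $\OO(k)$ neighbors and at most $s$ terminals. Finding even one small set with a small vertex boundary is as hard as \textsc{Densest $k$-Subgraph}~\cite{ALLS24}. Here, however, we want all the components together and pay for a shared boundary vertex once. An LP does this at a loss of $\OO(\log s)=\OO(\log k)$, and the choice of $s$ makes the resulting separator have size at most $|T|/2+\OO(\log k)\,h_k(\sigma)$.

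We next run a treewidth approximation on each component. If it succeeds, the whole component can be eliminated with degree $K$. If it fails, the component contains more than $k$ of the vertices counted by $h_k(\sigma)$, and they pay for keeping its $\OO(s)$ terminals. The separator and the kept terminals form the next terminal set.

Cutting a set creates new boundary, so the degrees could grow from round to round. We prevent this by uncrossing the separator until no component can lower its boundary by growing. Submodularity then shows that the components inherit their old orderings with no loss.

\subsection{Merging the scales}

The terminal sets for different scales are unrelated, and eliminating the non-terminals of one scale can ruin the ordering of another. We therefore work from the largest scale down. At each scale we postpone the vertices that are already placed, along with the terminals of the next smaller scale. The number of placed vertices grows by a factor of $3$ per scale, while the degree they pay falls by a factor of $4$. The overhead is thus a convergent geometric series.

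\paragraph{Organization of the paper.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:steiner} proves the two structural lemmas on elimination forests. Section~\ref{sec:scale} computes the terminal set for one scale, and Section~\ref{sec:merge} merges the scales. Section~\ref{sec:app} treats \MF{}, and Section~\ref{sec:open} lists open problems. The LP rounding is in Appendix~\ref{sec:lp}.

\section{Preliminaries and notation}\label{sec:prelim}

All our objectives decompose over connected components, so we assume that $G=(V,E)$ is connected and that $n=|V|\ge2$. Logarithms are to base $2$.

\paragraph{Boundaries.} For $A\subseteq V$, let $N(A)$ be the set of vertices outside $A$ that have a neighbor in $A$, and let $N[A]=A\cup N(A)$. These always refer to $G$. Since $|N[A]|$ is a coverage function, the boundary size is submodular:
\begin{equation}\label{eq:sub}
|N(A\cap B)|+|N(A\cup B)|\le|N(A)|+|N(B)|.
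\end{equation}
Hence, given $C\subseteq Q$, we can minimize $|N(C')|$ over $C\subseteq C'\subseteq Q$ in polynomial time. We identify a component with its vertex set.

\paragraph{Orderings.} Let $\sigma$ be an ordering of a set $D\subseteq V$. For $v\in D$, let $\Gamma_v$ be the component containing $v$ in $G[\{u\in D:u\le_\sigma v\}]$, and let $N_v=N(\Gamma_v)$. When $D$ is eliminated first in the order $\sigma$, the neighbors of $v$ at its turn are exactly $N_v$~\cite{RTL76}. So $d_\sigma(v)=|N_v|$. The \emph{width} of $\sigma$ is $\max_v d_\sigma(v)$.

\begin{definition}
A set $D\subseteq V$ is \emph{$K$-eliminable} if it has an ordering of width at most $K$. Our algorithms always store such an ordering with the set.
\end{definition}

If $D=V$, the \emph{filled graph} of $\sigma$ joins each $v$ to $N_v$. It is a chordal supergraph of $G$ with $\sum_vd_\sigma(v)$ edges, and every chordal supergraph contains a filled graph. The least width of an ordering of $V$ is $\tw(G)$. For such orderings we write $h_k(\sigma)=|\{v:d_\sigma(v)>k\}|$.

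\paragraph{Elimination forests.} The \emph{parent} of $v\in D$ is the earliest vertex of $N_v\cap D$, if there is one. This defines the elimination forest on $D$; see~\cite{Liu90}. The descendants of $v$, including $v$, form the set $\Gamma_v$. The set $N_v\cap D$ consists of proper ancestors of $v$, and ancestors come later in $\sigma$. If $w$ is the parent of $v$, then
\begin{equation}\label{eq:parent}
N_v\subseteq\{w\}\cup N_w,\qquad\text{and so}\qquad d_\sigma(w)\ge d_\sigma(v)-1 .
\end{equation}

\begin{observation}\label{obs:basic}
Let $\sigma$ be an ordering of $D$.
\begin{enumerate}[(a)]
\item If $\tau$ is the restriction of $\sigma$ to $C\subseteq D$, then $d_\tau(v)\le|N(\Gamma_v\cap C)|\le d_\sigma(v)+|N(C)|$ for all $v\in C$.
\item If $C$ is a component of the graph induced by an initial segment of $\sigma$, then $|N(C)|$ is at most the width of $\sigma$.
\item If $D=V$, then deleting the vertices with $d_\sigma(v)>k$ leaves a graph of treewidth at most $k$.
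\end{enumerate}
\end{observation}
\begin{proof}
For (a), the set that defines $d_\tau(v)$ is a component of $G[\Gamma_v\cap C]$. Its boundary lies in $N(\Gamma_v\cap C)\subseteq N_v\cup N(C)$. For (b), $C=\Gamma_v$ for the last vertex $v$ of $C$. For (c), eliminate the remaining graph in the order $\sigma$. The neighbors of $v$ at its turn lie in $N_v$.
\end{proof}

Concatenating orderings shows that $D$ is $K$-eliminable if every component of $G[D]$ is. Also, a tree decomposition of $G[C]$ of width $w$ gives an ordering of $C$ of width at most $w+|N(C)|$.

\paragraph{Treewidth approximation.} We use the following result.

\begin{theorem}[Feige, Hajiaghayi and Lee~\cite{FHL08}]\label{thm:fhl}
There are a nondecreasing integer function $a(w)=\OO(w\sqrt{\log 2w})$ and a polynomial-time algorithm that, given a graph of treewidth at most $w\ge1$, finds a tree decomposition of width at most $a(w)$. On graphs that exclude a fixed minor, one can take $a(w)=\OO(w)$.
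\end{theorem}

We make polynomially many calls to randomized subroutines, and we assume from now on that they all succeed.

\section{Steiner decompositions of elimination forests}\label{sec:steiner}

Sample sets for edge cuts are built by cutting a spanning tree into parts of similar weight~\cite{FM06,ALLS24}. In this section we cut an elimination forest in the same way, and we derive two consequences.

\subsection{Cutting the forest}

\begin{lemma}\label{lem:steiner}
Let $\sigma$ be an ordering of $D$ with elimination forest $F$, let $M,S_0\subseteq D$, and let $s\ge1$ be an integer. In polynomial time we can find $S_0\subseteq S\subseteq D$ with $|S|\le2|S_0|+2|M|/s$ and the following properties. Let $Y=\bigcup_{w\in S}(\{w\}\cup N_w)$. Let $P$ be a component of $F-S$, called a \emph{part}, and let $r$ be its top node.
\begin{enumerate}[(i)]
\item $|P\cap M|<s$.
\item At most one node $u\in S$ has its parent in $P$. We call $u$ the \emph{exit} of $P$. If there is no exit, we read $\Gamma_u$ and $N_u$ as empty.
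\item $P=\Gamma_r\setminus\Gamma_u$, \ $Y\cap P\subseteq N_u$, \ and $N_r\cap D\subseteq Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Repeatedly select a deepest node whose current subtree contains at least $s$ nodes of $M$, and remove that subtree. This selects at most $|M|/s$ nodes and ensures (i). Add $S_0$, and close the set under lowest common ancestors, which at most doubles its size. If a part had two exits, their lowest common ancestor would lie in the part and in $S$. This proves (ii), and $P=\Gamma_r\setminus\Gamma_u$ follows.

Let $y\in Y\cap P$. Then $y\in N_w$ for some $w\in S$. The node $w$ is a descendant of $y$ outside $P$, so $\Gamma_w\subseteq\Gamma_u$. Thus $y$ has a neighbor in $\Gamma_u$, and $y\in N_u$. Finally, if $r$ has a parent, then the parent is in $S$ and $N_r\subseteq Y$ by~\eqref{eq:parent}. Otherwise $N_r\cap D=\emptyset$.
\end{proof}

We will use the following fact twice.
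\begin{equation}\label{eq:avoid}
\text{A connected set that avoids $N_u$ and is not contained in $\Gamma_u$ has no vertex or neighbor in $\Gamma_u$.}
\end{equation}

\subsection{Small separators from a good ordering}

Let $\sigma$ be an ordering of $V$, and let $k\ge1$ be an integer. The nodes with $d_\sigma(v)>k$ induce a subforest of the elimination forest. A \emph{$k$-core} is a component of this subforest that contains a node with $d_\sigma(v)>2k$.

\begin{observation}\label{obs:core}
Let $R$ be a $k$-core with top node $r$. Then $|R|\ge k+1$, $|N_r|\le k+1$, and $N_v\subseteq R\cup N_r$ for all $v\in R$.
\end{observation}
\begin{proof}
Since $\sigma$ orders all of $V$, every node of positive elimination degree has a parent. By~\eqref{eq:parent}, a node of degree above $2k$ and its next $k$ ancestors all have degree above $k$. The parent of $r$ has degree at most $k$, so $|N_r|\le k+1$. The last claim follows by applying~\eqref{eq:parent} along the path from $v$ to $r$.
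\end{proof}

\begin{definition}
Let $T\subseteq V$. A set $Z\subseteq V$ is a \emph{$(b,s)$-separator for $T$} if every component $C$ of $G-Z$ has $|N(C)|\le b$ and $|C\cap T|\le s$.
\end{definition}

\begin{lemma}\label{lem:exist}
For every ordering $\sigma$ of $V$, every $T\subseteq V$ and all integers $k,s\ge1$, there is a $(5k,s)$-separator for $T$ of size at most $5h_k(\sigma)+6k|T|/s$.
\end{lemma}
\begin{proof}
Write $h=h_k(\sigma)$. Apply Lemma~\ref{lem:steiner} with $M=T$ and with $S_0$ the set of top nodes of the $k$-cores. By Observation~\ref{obs:core}, $|S_0|\le h/(k+1)$. Let $Z$ be the union of $Y$ and all the cores.

A node of $S$ outside the cores has degree at most $2k$, so it contributes at most $2k+1$ vertices to $Y$. Outside the cores, the top of a core contributes at most $k+1$ vertices, and the other nodes of that core contribute nothing new. Hence
\[
|Z|\le h+(2k+1)|S|\le5h+6k|T|/s .
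\]

Let $C$ be a component of $G-Z$ and let $v$ be its last vertex, so that $C\subseteq\Gamma_v$. The vertex $v$ is in no core, so $|N_v|\le2k$. Let $P$ be the part containing $v$, with exit $u$. Since $N_u\subseteq Z$, fact~\eqref{eq:avoid} shows that $C$ has no vertex or neighbor in $\Gamma_u$. In particular $C\subseteq P$, and so $|C\cap T|<s$.

The set $\Gamma_v\setminus\Gamma_u\subseteq P$ meets no core. Indeed, the top of such a core would be a proper descendant of $v$ in $S$, which would put the whole core inside $\Gamma_u$. Now let $y\in N(C)\setminus N_v$. Then $y\in Z\cap(\Gamma_v\setminus\Gamma_u)\subseteq Y\cap P\subseteq N_u$. If such a $y$ exists, it is a proper ancestor of $u$, so the parent of $u$ lies in $\Gamma_v\setminus\Gamma_u$. That parent has degree at most $2k$, and $|N_u|\le2k+1$ by~\eqref{eq:parent}. We conclude that $|N(C)|\le4k+1\le5k$.
\end{proof}

\subsection{Postponing a set of vertices}

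\begin{lemma}\label{lem:postpone}
Let $\sigma$ be an ordering of $D$ of width at most $K$, where $K\ge1$ is an integer, and let $M\subseteq D$. In polynomial time we can find $M\subseteq M'\subseteq D$ with $|M'|\le3|M|$ and an ordering $\tau$ of $D$ of width at most $4K$ in which $D\setminus M'$ precedes $M'$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:steiner} with $S_0=\emptyset$ and $s=K+1$, and let $M'=M\cup(Y\cap D)$. Since $|Y|\le(K+1)|S|\le2|M|$, we have $|M'|\le3|M|$. Let $\tau$ list $D\setminus M'$ and then $M'$, each in the order $\sigma$. The symbols $\Gamma_v$ and $N_v$ refer to $\sigma$. Note that
\begin{equation}\label{eq:later}
\text{a vertex of $M'$ comes after all of its proper descendants in $\tau$.}
\end{equation}

Fix $v\in D$, and let $A$ be the component containing $v$ in $G[\{w\in D:w\le_\tau v\}]$. We must bound $|N(A)|$. Every vertex of $N(A)\cap D$ comes after $v$ in $\tau$.

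If $v\in S$, then $v\in M'$ and $N_v\cap D\subseteq M'$. By~\eqref{eq:later}, $A=\Gamma_v$, and so $|N(A)|\le K$.

Otherwise $v$ lies in a part $P$ with top $r$ and exit $u$. The vertices of $N_r\cap D$ are proper ancestors of $v$ in $M'$. By~\eqref{eq:later}, $A$ avoids $N_r$, so $A\subseteq\Gamma_r$. Consider where a vertex $y\in N(A)$ can lie.
\begin{itemize}
\item If $y\notin\Gamma_r$, then $y\in N_r$. There are at most $K$ such vertices.
\item If $y\in\Gamma_u$, then by~\eqref{eq:avoid} the set $A$ contains some $z\in N_u$. This $z$ is a proper ancestor of $y$ in $M'$, so $y<_\tau z\le_\tau v$. This is impossible.
\item The set $P\cap M'$ has at most $K$ vertices of $M$ and at most $|N_u|\le K$ vertices of $Y$.
\item If $y\in P\setminus M'$, then $v<_\tau y$ forces $v\notin M'$ and $v<_\sigma y$. Then $A\subseteq\Gamma_v$ and $y\in N_v$. There are at most $K$ such vertices.
\end{itemize}
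In total, $|N(A)|\le4K$.
\end{proof}

\section{Terminal sets via LP rounding}\label{sec:scale}

In this section we solve one scale. We need an approximation algorithm for $(b,s)$-separators whose loss depends only on $s$. Its proof is in Appendix~\ref{sec:lp}.

\begin{lemma}\label{lem:lp}
There is a function $1\le\lambda(s)=\OO(\log2s)$ with the following property. Given $T\subseteq V$ and integers $b,s\ge1$, in polynomial time we can find a set $Z$ and sets $Q_v\subseteq V$ for $v\in T$ such that
\begin{enumerate}[(i)]
\item $|N(Q_v)|\le4b$ and $|Q_v\cap T|\le4s$ for all $v\in T$;
\item every component of $G-Z$ that meets $T$ is contained in some $Q_v$;
\item $|Z|\le\lambda(s)\,|Z^*|$ for every $(b,s)$-separator $Z^*$ for $T$.
\end{enumerate}
On graphs that exclude a fixed minor, one can take $\lambda(s)=\OO(1)$.
\end{lemma}

The sets $Q_v$ may overlap, and a component of $G-Z$ may have a much larger boundary than the set that contains it. We repair this first.

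\subsection{Uncrossing}

Say that a family $\QQ$ of vertex sets \emph{covers} $G-Z$ if every component of $G-Z$ is contained in a member of $\QQ$.

\begin{lemma}\label{lem:uncross}
Given $Z$ and a family $\QQ$ that covers $G-Z$, in polynomial time we can find $Z'$ with $|Z'|\le|Z|$ such that $\QQ$ covers $G-Z'$. Moreover, whenever a component $C$ of $G-Z'$ is contained in $Q\in\QQ$,
\begin{enumerate}[(i)]
\item $|N(C)|\le|N(Q)|$, and
\item restricting an ordering of $Q$ to $C$ does not increase its width.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that there are a component $C$ of $G-Z$, a member $Q\in\QQ$ and a set $C\subseteq C'\subseteq Q$ with $|N(C')|<|N(C)|$. Replace $Z$ by $(Z\setminus C')\cup N(C')$.

We have $N(C)\subseteq Z$ and $N(C)\subseteq N[C']$. So the replacement removes all of $N(C)\setminus N(C')$ from $Z$, and it adds only vertices of $N(C')\setminus N(C)$. Hence $|Z|$ decreases. A new component that meets $C'$ is contained in $C'\subseteq Q$. A new component that avoids $C'$ also avoids the old $Z$, so it lies in an old component. Thus $\QQ$ still covers $G-Z$.

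After at most $n$ replacements we reach a set $Z'$ for which no replacement is possible. Taking $C'=Q$ gives (i). For (ii), let $\sigma$ be an ordering of $Q$ and let $v\in C$. Since $C\subseteq\Gamma_v\cup C\subseteq Q$, we have $|N(\Gamma_v\cup C)|\ge|N(C)|$. By~\eqref{eq:sub}, $|N(\Gamma_v\cap C)|\le|N_v|$. Now apply Observation~\ref{obs:basic}(a).
\end{proof}

\subsection{Shrinking the terminal set}

For an integer $k\ge1$, let $s(k)$ be the least positive integer $s$ with $s\ge12k\lambda(s)$. Define
\[
K(k)=a(2k)+20k,\qquad\beta(k)=10\lambda(s(k))+8s(k)/k .
\]
In general, $K(k)=\OO(k\sqrt{\log2k})$ and $\beta(k)=\OO(\log2k)$. On graphs that exclude a fixed minor, $K(k)=\OO(k)$ and $\beta(k)=\OO(1)$.

\begin{theorem}\label{thm:scale}
Given an integer $k\ge1$, in polynomial time we can find $T\subseteq V$ such that $V\setminus T$ is $K(k)$-eliminable and $|T|\le\beta(k)\,h_k(\sigma)$ for every ordering $\sigma$ of $V$.
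\end{theorem}
\begin{proof}
Write $s=s(k)$, $\lambda=\lambda(s)$ and $K=K(k)$. We maintain $T$ such that $D=V\setminus T$ is $K$-eliminable, starting from $T=V$. Each round has the following steps.
\begin{enumerate}
\item Run Lemma~\ref{lem:lp} with $b=5k$ to obtain $Z_0$ and the sets $Q_v$.
\item Apply Lemma~\ref{lem:uncross} to $Z_0$ and the family $\{Q_v:v\in T\}\cup\{D\}$, obtaining $Z_1$.
\item For each component $C$ of $G-Z_1$ that meets $T$, run Theorem~\ref{thm:fhl} on $G[C]$. Call $C$ \emph{good} if the width found is at most $a(2k)$, and \emph{bad} otherwise. Let $Z_2$ consist of $Z_1$ and the terminals in bad components.
\item Apply Lemma~\ref{lem:uncross} to $Z_2$ and the family consisting of $D$ and the good components, obtaining $T'$.
\item If $|T'|<|T|$, replace $T$ by $T'$ and start a new round. Otherwise return $T$.
\end{enumerate}
There are at most $n+1$ rounds.

\emph{The invariant.} A component that avoids $T$ lies in $D$, so the family in step~2 covers $G-Z_0$. A component $C$ of $G-Z_1$ that meets $T$ does not lie in $D$, so it lies in some $Q_v$. Hence
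\[
|N(C)|\le20k\qquad\text{and}\qquad|C\cap T|\le4s .
\]
It follows that every good component is $K$-eliminable. Every component of $G-Z_2$ is either a good component or a subset of $D$. So the family in step~4 covers $G-Z_2$, and all its members are $K$-eliminable. By Lemma~\ref{lem:uncross}(ii), every component of $G-T'$ is $K$-eliminable, and therefore so is $V\setminus T'$.

\emph{The size.} Fix $\sigma$ and write $h=h_k(\sigma)$. By Lemmas~\ref{lem:exist} and~\ref{lem:lp} and the choice of $s$,
\[
|Z_1|\le|Z_0|\le\lambda\big(5h+6k|T|/s\big)\le5\lambda h+|T|/2 .
\]
A bad component has treewidth greater than $2k$. Deleting a vertex lowers treewidth by at most one, so by Observation~\ref{obs:basic}(c) the component contains more than $k$ vertices with $d_\sigma(v)>k$. The components are disjoint, so at most $h/k$ of them are bad. Thus
\[
|T'|\le|Z_2|\le|T|/2+(5\lambda+4s/k)\,h .
\]
In the last round $|T|\le|T'|$, which gives $|T|\le\beta(k)\,h$.
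\end{proof}

\section{\CC{} via merging the scales}\label{sec:merge}

For $i=0,1,2,\dots$, run Theorem~\ref{thm:scale} with $k=4^i$. This gives a set $T_i$ and an ordering $\sigma_i$ of $V\setminus T_i$ of width at most $K_i=K(4^i)$. Stop at the first index $q$ with $T_q=\emptyset$. If $4^i\ge t$, then some ordering $\sigma$ has $h_{4^i}(\sigma)=0$, and so $T_i=\emptyset$. Hence $4^q\le4t$. Define
\[
\alpha=\max_{0\le i\le q}K_i/4^i,\qquad\beta=\max_{0\le i\le q}\beta(4^i).
\]
Then $\alpha=\OO(\sqrt{\log t})$ and $\beta=\OO(\log t)$. Both are constants on graphs that exclude a fixed minor.

\begin{theorem}\label{thm:merge}
In polynomial time we can find an ordering $\pi$ of $V$ such that the following hold for every ordering $\sigma$ of $V$.
\begin{enumerate}[(a)]
\item For every real $p\ge1$, \ $\sum_vd_\pi(v)^p\le22\beta\,(80\alpha)^p\sum_vd_\sigma(v)^p$.
\item For every integer $j\ge1$,
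\[
\sum_{v:\ d_\pi(v)>8K(4^j)}d_\pi(v)\ \le\ 1280\,\alpha\beta\sum_{v:\ d_\sigma(v)>4^{j-1}}d_\sigma(v).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Set $T_{-1}=V$ and $U_{q+1}=\emptyset$. We define $U_q,U_{q-1},\dots,U_0$ in turn, maintaining $T_i\subseteq U_{i+1}$. Given $U_{i+1}$, apply Lemma~\ref{lem:postpone} to $\sigma_i$ and $M=(U_{i+1}\cup T_{i-1})\setminus T_i$. Let $M_i'$ and $\tau_i$ be its output, and put $U_i=M_i'\cup T_i$. Then $U_i\supseteq U_{i+1}\cup T_{i-1}$, and in particular $U_0=V$. Since $T_i\subseteq U_{i+1}$, we also have
\begin{equation}\label{eq:rec}
|U_i|\le3|U_{i+1}|+3|T_{i-1}| .
\end{equation}
The ordering $\pi$ lists the blocks $U_0\setminus U_1,\ U_1\setminus U_2,\ \dots,\ U_q\setminus U_{q+1}$ in this order, with block $i$ sorted by $\tau_i$.

\emph{Degrees.} Let $v\in U_i\setminus U_{i+1}\subseteq M_i'$, and let $C$ be the component of $G-U_{i+1}$ that contains $v$. The set $V\setminus U_i$ is the initial segment of $\tau_i$ that precedes $M_i'$. So the vertices up to $v$ in $\pi$ are exactly the vertices up to $v$ in $\tau_i$ that lie outside $U_{i+1}$. Hence $d_\pi(v)$ is the elimination degree of $v$ in the restriction of $\tau_i$ to $C$. By Observation~\ref{obs:basic}(a), $d_\pi(v)\le4K_i+|N(C)|$.

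If $i=q$, then $N(C)=\emptyset$. Otherwise $V\setminus U_{i+1}$ is an initial segment of $\tau_{i+1}$, and Observation~\ref{obs:basic}(b) gives $|N(C)|\le4K_{i+1}$. In both cases,
\begin{equation}\label{eq:deg}
d_\pi(v)\le20\alpha\cdot4^i\qquad\text{and}\qquad d_\pi(v)\le8K(4^{i+1}).
\end{equation}

\emph{Counting.} Fix $p\ge1$, and for $0\le j\le q$ let $W_j=\sum_{i=j}^q4^{ip}|U_i|$. By~\eqref{eq:rec},
\[
W_j\le3\cdot4^{-p}\,W_j+3\sum_{i=j}^q4^{ip}|T_{i-1}|,\qquad\text{and so}\qquad W_j\le12\sum_{i=j}^q4^{ip}|T_{i-1}| .
\]
For $j\ge1$, Theorem~\ref{thm:scale} and a geometric sum for each vertex give
\[
\sum_{i=j}^q4^{ip}|T_{i-1}|\le4^p\beta\sum_{i\ge j-1}4^{ip}h_{4^i}(\sigma)\le\frac43\cdot4^p\beta\sum_{v:\ d_\sigma(v)>4^{j-1}}d_\sigma(v)^p .
\]

For (a), take $j=0$. The term $i=0$ equals $n$. Since $G$ is connected, only the last vertex of $\sigma$ has elimination degree $0$, so $n\le2\sum_vd_\sigma(v)^p$. Therefore
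\[
W_0\le(24+16\cdot4^p\beta)\sum_vd_\sigma(v)^p\le22\cdot4^p\beta\sum_vd_\sigma(v)^p .
\]
By~\eqref{eq:deg}, $\sum_vd_\pi(v)^p\le(20\alpha)^pW_0$, and (a) follows.

For (b), take $p=1$. By~\eqref{eq:deg}, a vertex with $d_\pi(v)>8K(4^j)$ lies in a block with index at least $j$. If $j>q$ there is no such vertex. Otherwise the left side of (b) is at most $20\alpha W_j$, and $W_j$ is at most $64\beta$ times the sum on the right side.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:minor}]
Theorem~\ref{thm:merge}(a) gives $\|d_\pi\|_p\le80\alpha\,(22\beta)^{1/p}\|d_\sigma\|_p$ for all finite $p\ge1$. The case $p=\infty$ follows by taking the limit. Now substitute the bounds on $\alpha$ and $\beta$. The ratio is $\OO(\alpha\beta)$ for \CC{} and $\OO(\alpha^2\beta)$ for \OC.
\end{proof}

\section{Applications}\label{sec:app}

We now turn to \MF. A \emph{fill edge} of a chordal supergraph is an edge that is not in $G$. Fix an optimal chordal supergraph $H^*$, with $\opt$ fill edges, and an ordering $\sigma^*$ whose filled graph is contained in $H^*$. We bound separately the fill edges that are due to vertices of large and of small elimination degree.

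\subsection{Vertices of large elimination degree}

\begin{lemma}\label{lem:large}
If $G$ has degeneracy $\delta\ge1$, then $\sum_{v:\ d_{\sigma^*}(v)>8\delta}d_{\sigma^*}(v)\le2\,\opt$.
\end{lemma}
\begin{proof}
Let $R$ be the union of the $4\delta$-cores of $\sigma^*$, and let $x=\sum_{v\in R}d_{\sigma^*}(v)$. The set $R$ contains every vertex of elimination degree above $8\delta$, and $x\ge4\delta|R|$. Let $R^+=R\cup\bigcup_{v\in R}N_v$. By Observation~\ref{obs:core}, $|R^+|\le2|R|$. The graph $H^*[R^+]$ has at least $x$ edges, and at most $\delta|R^+|\le x/2$ of them are edges of $G$. Hence $x/2\le\opt$.
\end{proof}

\subsection{\MF{} by removing needless edges}

Let $H$ be a chordal supergraph of $G$. Call a vertex $v$ \emph{clean in $H$} if $N(C)$ is a clique of $H$ for every component $C$ of $G-N[v]$. Recall that neighborhoods are taken in $G$, so $N(C)\subseteq N(v)$. This is the condition of Lekkerkerker and Boland~\cite{LB62}, which was used for minimal triangulations in~\cite{BBHSV06}.

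\begin{lemma}\label{lem:clean}
Let $H$ be a chordal supergraph of $G$.
\begin{enumerate}[(i)]
\item A vertex that is incident with no fill edge of $H$ is clean in $H$.
\item In polynomial time we can find a chordal graph $H'$ with $G\subseteq H'\subseteq H$ such that no clean vertex of $H'$ is incident with a fill edge of $H'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), suppose that $x,y\in N(C)$ are nonadjacent in $H$. Take a shortest $x$--$y$ path of $H$ with interior in $C$. As $v$ has no $H$-neighbor in $C$, this path and $v$ form an induced cycle of length at least $4$, a contradiction.

For (ii), suppose that $v$ is clean and is incident with a fill edge. Replace $H$ by the union of $H[N[v]]$ and the graphs $H[N[C]]$, over all components $C$ of $G-N[v]$. The new graph contains $G$. It arises by gluing chordal graphs along the cliques $N(C)$, so it is chordal. It has no fill edge at $v$. Each such step deletes an edge, so repeating it takes polynomial time.
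\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Compute $\pi$ by Theorem~\ref{thm:merge}, apply Lemma~\ref{lem:clean}(ii) to its filled graph, and output the resulting graph $H'$.

Let $j$ be the least integer with $4^{j-1}\ge8\delta$, and let $L=8K(4^j)=\OO(\delta\sqrt{\log2\delta})$. Call $v$ \emph{low} if $d_\pi(v)\le L$. Charge each fill edge of $H'$ to its earlier endpoint in $\pi$, so that $v$ is charged at most $d_\pi(v)$. By Theorem~\ref{thm:merge}(b) and Lemma~\ref{lem:large}, the vertices that are not low are charged at most $2560\,\alpha\beta\,\opt$ in total.

We next count the low vertices $v$ that are incident with a fill edge of $H'$. At most $2\,\opt$ of them are incident with a fill edge of $H^*$. Any other such $v$ is clean in $H^*$ but not in $H'$, by Lemma~\ref{lem:clean}. So $v$ has two $G$-neighbors $x,y$ that are adjacent in $H^*$ and not in $H'$. In particular, $xy$ is a fill edge of $H^*$.

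Fix such a pair $xy$. Since $H'$ has no induced $4$-cycle, the common $G$-neighbors of $x$ and $y$ form a clique of $H'$, and hence of the filled graph of $\pi$. The earliest low vertex in this clique has all the other low ones as later neighbors. So the clique contains at most $L+1$ low vertices.

Thus at most $(L+3)\,\opt$ low vertices are charged, and $H'$ has at most
\[
\big(L(L+3)+2560\,\alpha\beta\big)\,\opt
\]
fill edges. By Lemma~\ref{lem:large}, $t\le\max\{8\delta,2\,\opt\}$. As $\alpha\beta=\OO(\log^{3/2}t)$, this gives the first ratio. If $G$ excludes a fixed minor, then $\delta$, $L$, $\alpha$ and $\beta$ are all bounded by constants.
\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

\paragraph{\MF{} on dense graphs.} Our analysis pays for every large bag, even one that is almost a clique of $G$. This is why Theorem~\ref{thm:fill} depends on the degeneracy. Does \MF{} have a polylogarithmic approximation on all graphs?

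\paragraph{The exponent.} The ratio for \CC{} is the product of a factor $\log t$ from the LP and a factor $\sqrt{\log t}$ from treewidth approximation. Can the two losses be made to add, giving $\OO(\log t)$?

\paragraph{Fast algorithms.} We solve many large LPs. It would be useful to replace them by flow computations, as the cut-matching game of~\cite{ALLS24} does for sparsest cut, and to reach a polylogarithmic ratio in almost-linear time.

\appendix
\section{Appendix}\label{sec:lp}

We prove Lemma~\ref{lem:lp}. The rounding is that of C\u{a}linescu, Karloff and Rabani~\cite{CKR04} with only terminals as centers, as in~\cite{Lee19,GLLMW19,ALLS24}. What we add is a separate boundary budget for each terminal. For minor-free graphs we use the following decomposition theorem instead.

\begin{theorem}[\cite{KPR93,AGGNT19}]\label{thm:padded}
For every graph $J$ there is a constant $c_J$ with the following property. Given a $J$-minor-free graph with nonnegative edge lengths and a number $\Lambda>0$, one can sample in polynomial time a partition of the vertices such that any two vertices in the same cluster are at shortest-path distance at most $\Lambda$, and for all $u$ and $\rho\ge0$, the closed ball of radius $\rho$ around $u$ meets more than one cluster with probability at most $c_J\rho/\Lambda$.
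\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
We solve the following LP. It has variables $x_u$, $y_v(u)$ and $\ell_v(u)$ in $[0,1]$, for $u\in V$ and $v\in T$.
\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
\vspace{-2mm}
\begin{align*}
\min\ \textstyle\sum_{u\in V}x_u&\\
y_v(v)&\ge1-x_v&&\forall v\in T\\
y_v(w)+\ell_v(w)&\ge y_v(u)&&\forall v\in T\text{ and all ordered pairs }(u,w)\text{ with }uw\in E\\
\ell_v(u)&\le x_u&&\forall v\in T,\ u\in V\\
\textstyle\sum_{u\in V}\ell_v(u)&\le b&&\forall v\in T\\
\textstyle\sum_{u\in T}y_v(u)&\le s&&\forall v\in T
\end{align*}
\end{minipage}}\end{center}
A $(b,s)$-separator $Z^*$ gives a solution of value $|Z^*|$. Let $x$ be the indicator of $Z^*$. For $v\in T\setminus Z^*$, let $y_v$ and $\ell_v$ be the indicators of the component of $v$ in $G-Z^*$ and of its boundary. For $v\in T\cap Z^*$, let both be zero. In particular the LP is feasible, since $V$ is a $(b,s)$-separator.

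Fix an optimal solution. Let $\dist(v,u)$ be the least total $x$-value of a $v$--$u$ path, counting both ends. Following such a path from $v\in T$, the first three constraints give
\begin{equation}\label{eq:y}
y_v(u)\ge1-\dist(v,u).
\end{equation}

\textbf{The sets $Q_v$.} For $\theta\in[1/4,1/2]$, consider $Q=\{u:y_v(u)\ge\theta\}$. It contains at most $4s$ terminals. If $w\in N(Q)$, then $y_v(w)<\theta\le y_v(w)+\ell_v(w)$. So for uniformly random $\theta$, the expected size of $N(Q)$ is at most $4\sum_w\ell_v(w)\le4b$. There are at most $n+1$ distinct such sets, and we let $Q_v$ be one with the smallest boundary. This proves (i).

By~\eqref{eq:y}, $Q_v$ contains every $u$ with $\dist(v,u)\le1/2$. For (ii), it is therefore enough that each component of $G-Z$ that meets $T$ lies within $\dist$ at most $1/2$ of a single terminal.

\textbf{The rounding.} Put $\rho(v,u)=\dist(v,u)-x_u$. Choose $r\in[0,1/4]$ uniformly at random, and independently a uniformly random order of $T$. Assign each vertex $u$ to the first terminal $v$ with $\rho(v,u)\le r$, if there is one. Put $u$ into $Z$ if it is assigned to some $v$ and $\dist(v,u)>r$.

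Suppose that $u,w\notin Z$ are adjacent and that $u$ is assigned to $v$. Then $\rho(v,w)\le\dist(v,u)\le r$, so $w$ is assigned to $v$ or to an earlier terminal $v'$. In the second case $\rho(v',u)\le\dist(v',w)\le r$, which contradicts the assignment of $u$. So $w$ is assigned to $v$. Every terminal is assigned, because $\rho(v,v)=0$. Hence a component of $G-Z$ that meets $T$ is assigned entirely to one terminal $v$, and its vertices satisfy $\dist(v,u)\le r\le1/4$. This proves (ii).

We claim that $\Pr[u\in Z]\le4x_u\sum_{j=1}^{4s}1/j$. This is trivial if $x_u\ge1/4$, so assume that $x_u<1/4$. Only terminals $v$ with $\rho(v,u)\le1/4$ can receive $u$. Any two of them satisfy $\dist(v,v')\le\rho(v,u)+x_u+\rho(v',u)\le3/4$, and so $y_v(v')\ge1/4$ by~\eqref{eq:y}. By the last LP constraint there are at most $4s$ of them.

List these terminals as $v_1,v_2,\dots$ by nondecreasing $\rho(v_j,u)$. For $u$ to be assigned to $v_j$ and put into $Z$, two independent events must occur. First, $\rho(v_j,u)\le r<\rho(v_j,u)+x_u$, which has probability at most $4x_u$. Second, $v_j$ precedes $v_1,\dots,v_{j-1}$, which has probability $1/j$. Summing over $j$ proves the claim. Thus $\mathbb E|Z|=\OO(\log2s)\sum_ux_u$.

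\textbf{Minor-free graphs.} Give each edge $uw$ the length $(x_u+x_w)/2$, and apply Theorem~\ref{thm:padded} with $\Lambda=1/4$. Put $u$ into $Z$ if $x_u>1/4$, or if the ball of radius $x_u$ around $u$ meets more than one cluster. Then $\mathbb E|Z|\le(4+4c_J)\sum_ux_u$.

If $u,w\notin Z$ are adjacent and $x_u\ge x_w$, then $w$ lies in the ball of $u$, so the two are in the same cluster. Hence each component of $G-Z$ lies in one cluster. For a terminal $v$ and a vertex $u$ in the same component, $\dist(v,u)\le\Lambda+(x_u+x_v)/2\le1/2$. This again proves (ii).

In both cases we repeat the rounding $\OO(\log n)$ times and keep the smallest $Z$. By Markov's inequality, its size is at most twice the bound on the expectation with high probability. This proves (iii).
\end{proof}

\end{document}
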